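\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\field}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ver}{\textsf{V}}
\newcommand{\pro}{\textsf{P}}
\newcommand{\pL}{\ensuremath{\oplus\mathrm{L}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Streaming Verification of Maximum Weight Matching\\ with Polylogarithmic Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

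\begin{document}
\maketitle

\begin{abstract}
In a streaming interactive proof, a verifier reads its input once in small space and then checks the answer of an untrusted prover. The protocol of Abdullah, Daruki, Dutta Roy and Venkatasubramanian for maximum weight matching uses $O(\log^2 n)$ space and up to $\Theta(n\log n)$ bits of communication. We verify the exact optimum in general graphs with $O(\log n\log\log n)$ space and $O(\log^2 n\log\log n)$ communication, in $O(\log^2 n)$ rounds. A bound of $o(\log^2 n)$ on space, coins and communication would improve Savitch's theorem. With $O(\log n)$ rounds we obtain $O(\log n)$ space and $n^{\eps}$ communication. Weights may arrive in increments, and they may be exponentially large, at a cost nearly linear in their bit length. The main tool is an isolation lemma for perfect matchings in general graphs that uses $O(\log^2 n)$ random bits. It improves the $O(\log^3 n)$ bound of Svensson and Tarnawski and places general matching in quasi-$\mathrm{NC}^2$.
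\end{abstract}

\section{Introduction}
\label{sec:intro}

A client that cannot store its data can still check a computation that it has handed to a server. In a \emph{streaming interactive proof} (SIP) \cite{CTY}, the client, or \emph{verifier}, makes one pass over the input and then questions the untrusted server, or \emph{prover}. Maximum matching is a natural test for this model, because without a prover its exact value requires $\Omega(n^2)$ space on $n$-vertex graphs.

Abdullah, Daruki, Dutta Roy and Venkatasubramanian \cite{ADRV} gave a SIP for maximum weight matching in general graphs with $O(\log n)$ rounds, $O(\log^2 n)$ bits of space and $O((\rho+\log n)\log n)$ bits of communication. Here $\rho$ is the cardinality of an optimal matching, which can be $n/2$. This term pays for sending the matching and a dual solution. Their weights are polynomially bounded, and each weight must arrive in one piece. They asked whether the optimal value can be verified with less communication, and whether weights can be allowed to arrive in increments.

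In this paper we answer both questions and also remove the polynomial bound on the weights. Let $W$ bound the weights and put $\lambda=\log(nW)$. We verify the exact optimum with
\[
O(\log n\,\log\lambda)\ \text{bits of space}\qquad\text{and}\qquad O(\lambda\,\log n\,\log\lambda)\ \text{bits of communication}.
\]
The verifier is uniform, completeness is perfect, and the honest prover runs in expected polynomial time. Theorem~\ref{thm:main} gives a tradeoff between communication and rounds, and Table~\ref{tab:results} lists its main cases. The same bounds hold for a $3/2$-approximation of metric TSP.

\begin{table}[htbp]
\centering
\begin{tabular}{c|c|c|c|c}\hline
Protocol & Weights & Rounds & Verifier space & Communication\\\hline
\cite{ADRV} & $n^{O(1)}$ & $\log n$ & $\log^2 n$ & $(\rho+\log n)\log n$\\
\cite{ADRV} & $n^{O(1)}$ & $1$ & $\log n$ & $(\rho+n^{\eps})\log n$\\\hline
Theorem~\ref{thm:small} & $n^{O(1)}$ & $\log n$ & $\log n$ & $n^{\eps}$\\
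Theorem~\ref{thm:small} & $n^{O(1)}$ & $\log^2 n/\log\log n$ & $\log n$ & $\log^{2+\eps}n$\\
Theorem~\ref{thm:small} & $n^{O(1)}$ & $\log^2 n$ & $\log n\log\log n$ & $\log^2 n\log\log n$\\
Theorem~\ref{thm:main} & $W$ & $\lambda\log n$ & $\log n\log\lambda$ & $\lambda\log n\log\lambda$\\\hline
\end{tabular}
\caption{SIPs for maximum weight matching in general graphs. Space and communication are in bits. Constant factors, which may depend on the constant $\eps>0$, are omitted.}
\label{tab:results}
\end{table}

\paragraph*{Significance of our Results.}
For polynomial weights, space and communication are within a factor $O(\log\log n)$ of natural limits (Section~\ref{sec:limits}). Space $\Omega(\log n)$ is necessary. A protocol with $o(\log^2 n)$ space, coins and communication would decide directed reachability in deterministic space $o(\log^2 n)$, improving Savitch's theorem \cite{Savitch}. For large weights, the answer alone can have $\log W$ bits.

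The bare existence of some polylogarithmic protocol for small weights is implicit in earlier work. As noted in \cite{ADRV}, one can apply the protocol of \cite{GKR,CTY} to a parallel matching algorithm. The difficulty is that the classical algorithms \cite{Lovasz,MVV} use polynomially many random bits, which the verifier can neither store nor send. One can build good random strings into a non-uniform verifier, or restrict to bipartite graphs and use \cite{CGGRT}. For a uniform verifier and general graphs, the best derandomization we know of is that of Svensson and Tarnawski \cite{ST}. Applying \cite{GKR} to their circuits costs about $\log^6 n$ field elements, and even naming one of their weight functions takes order $\log^3 n$ bits. None of these routes handles exponentially large weights.

We show that $O(\log^2 n)$ random bits isolate a perfect matching in any graph (Theorem~\ref{thm:iso}). This matches the bipartite bound of Fenner, Gurjar and Thierauf \cite{FGT}. It also improves the deterministic parallel algorithm of \cite{ST} from depth $O(\log^3 n)$ and size $n^{O(\log^2 n)}$ to depth $O(\log^2 n)$ and size $n^{O(\log n)}$ (Corollary~\ref{cor:qnc}).

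We do not obtain polylogarithmic communication and $O(\log n)$ rounds at the same time, and we do not improve the constant-round protocol of \cite{ADRV}.

\section{Related Work}

\paragraph*{Outsourced computation.}
The sum-check protocol is due to Lund, Fortnow, Karloff and Nisan \cite{LFKN}. Goldwasser, Kalai and Rothblum \cite{GKR} used it to delegate low-depth circuits, and Cormode, Thaler and Yi \cite{CTY} showed that the verifier can be a streaming algorithm. Thaler \cite{Thaler13} gave a direct protocol for matrix products and powers. Cook \cite{Cook} and Cook and Rothblum \cite{CR} verify space-$S$ computations in time $\tilde O(n+S^2)$. Section~\ref{sec:protocols} adapts these protocols, and we claim no new idea there.

\paragraph*{Streaming Graph Verification.}
If the prover sends a single message, the product of space and communication for matching is $\Omega(n^2)$ \cite{CCMT}. Thaler \cite{Thaler16} met this bound, up to logarithmic factors, with both costs $\tilde O(n)$. Chakrabarti, Ghosh and Thaler \cite{CGT} met it whenever the communication is at least $\rho$ and the space is at least $n$, and also for all smaller values of the space. These protocols all transmit a matching.

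\paragraph*{Parallel Matching Algorithms.}
Lov\'asz \cite{Lovasz} and Mulmuley, Vazirani and Vazirani \cite{MVV} reduced matching to determinants using randomness. Fenner, Gurjar and Thierauf \cite{FGT} isolate a bipartite matching in $\log n$ phases. Svensson and Tarnawski \cite{ST} handle general graphs in $\log^2 n$ phases, using a growing laminar family of tight odd sets. We work in their framework. Recently Chatterjee, Ghosh, Gurjar, Raj and Thierauf \cite{CGGRT} placed bipartite matching in NC by a different method; see also \cite{KS}. Weight scaling for general graphs was developed for sequential algorithms \cite{GT,DPS}. Our scaling step rests on an idea of Cygan, Gabow and Sankowski \cite{CGS}, also used by Sankowski \cite{Sankowski}: the blossoms of an optimal dual can be read off from the optimal values after single vertex deletions.

\section{Preliminaries}
\label{sec:prelim}

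A SIP for a function $f$ has a randomized verifier \ver{} and a prover \pro. Both read the stream, and afterwards they exchange messages. Finally \ver{} outputs a value or rejects. Some prover must make \ver{} output the value of $f$ with probability at least $2/3$, and no prover may make it output a wrong value with probability more than $1/3$. Completeness is \emph{perfect} if the first probability is $1$. Logarithms are in base $2$.

\paragraph*{Input Model.}
The vertex set is $[n]$, where we may assume that $n\ge4$ is even, and $E$ is the set of all pairs of vertices. A token $(u,v,\Delta)$ adds the integer $\Delta$ to the weight $w(uv)$, which is initially zero. The final weights lie in $\{0,\dots,W\}$, and a pair of weight zero is a non-edge. As in \cite{ADRV}, the stream has polynomial length. Precisely, a fixed polynomial in $n$ bounds both its number of bits and $\log W$. Inserting or deleting an edge together with its whole weight is a special case.

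We write $\opt(w)$ for the maximum weight of a matching. Since weights are nonnegative, it is attained by a perfect matching of the complete graph. For $x\in\mathbb R^E$ and $X\subseteq E$ let $x(X)=\sum_{e\in X}x(e)$. The set of pairs with exactly one end in $S$ is $\delta(S)$.

\paragraph*{Costs.}
A SIP has cost $(A,B)$ if \ver{} uses $O(A)$ bits of space and the parties exchange $O(B)$ bits. Messages are read as streams, and any coins that \ver{} remembers count towards its space. If the claimed answer is too long to store, \ver{} copies it to a write-only output before it accepts or rejects.

\paragraph*{Parity Logspace.}
A language is in \pL{} if some nondeterministic logspace machine, all of whose paths halt, has an odd number of accepting paths exactly on the members of the language. Call a function \emph{\pL-computable} if a deterministic logspace machine computes it with an oracle in \pL. We use two known facts.
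\begin{itemize}
\item $\mathrm L^{\pL}=\pL\subseteq\mathrm{NC}^2$; for the equality see \cite{HRV}. Hence \pL-computable functions are closed under composition, and for such a function $\Phi$ the language $\{(z,j):\text{bit $j$ of $\Phi(z)$ is }1\}$ is in \pL.
\item For each $n$ there is a logspace-constructible acyclic digraph, with arcs labelled by $1$ or by entries of an $n\times n$ matrix $A$, with the following property \cite{MV}. Over any commutative ring of characteristic two, $\det A$ is the sum, over all paths from the source to the sink, of the product of the labels.
\end{itemize}

\section{Overview of our Techniques}

The prover never sends a matching. For small weights, $\opt(w)$ is half the degree of the determinant of a randomized Tutte matrix. That degree is \pL-computable, and a \pL{} computation can be verified by $O(\log n)$ matrix squarings, each with $O(\log n)$ short messages. So the communication is about $\log^2 n$ plus the number of random bits in the Tutte matrix.

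To use few random bits, we pass to smaller and smaller faces of the perfect matching polytope by maximizing hashed weights. An alternating cycle in a face crosses each tight odd cut twice or not at all. Join the two crossing edges by a chord. For a laminar family of cuts these chords form an outerplanar graph, so the cycle can be halved repeatedly into \emph{pieces} with a bounded boundary. The way a piece crosses the cuts is described by $O(\log n)$ bits. After phase $i$, this description determines every piece with at most $2^i$ edges. Pieces of twice the size are then polynomially many, and one more hash function separates them. In \cite{ST}, each doubling of size needs $\log n$ phases to deal with chains of tight sets. Pieces deal with chains and cycles together.

For large weights we read $\Theta(\log n)$ bits of each weight at a time. After each step we replace the weights by polynomially bounded ones that preserve the suboptimality of every nearly optimal matching. This replacement is again \pL-computable, so the whole computation is an iteration of one \pL-computable map.

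\section{Some Useful Protocols}
\label{sec:protocols}

Fix $h=2^a$ with $2\le h\le n$. Let $\field$ be a field of characteristic two and order $q\ge h$, and identify a set $H\subseteq\field$ of size $h$ with $\{0,1\}^a$. Let $L_\beta$, for $\beta\in H$, be the Lagrange basis polynomials on $H$, and put
\[
\chi(u,x)=\prod_{i=1}^d\sum_{\beta\in H}L_\beta(u_i)L_\beta(x_i)\qquad(u,x\in\field^d).
\]
The \emph{extension} of $f\colon H^d\to\field$ is $\tilde f(x)=\sum_{u\in H^d}f(u)\chi(u,x)$. It is the unique polynomial of degree less than $h$ in each variable that agrees with $f$ on $H^d$. For a fixed point $r$, the value $\tilde f(r)$ can be accumulated as the entries of $f$ stream past.

A protocol \emph{reduces} one claim to another \emph{with error $\eta$} if two conditions hold. If the first claim is true and \pro{} is honest, then \ver{} does not reject and the second claim is true. If the first claim is false then, except with probability $\eta$, either \ver{} rejects or the second claim is false.

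\paragraph*{The \textsc{SumCheck} Protocol.}

\begin{lemma}[\cite{LFKN}]
\label{lem:sumcheck}
Let $g$ be a polynomial in $d$ variables of degree at most $D$ in each. A claim about $\sum_{u\in H^d}g(u)$ reduces to a claim about $g(r)$ with error $dD/q$, in $d$ rounds. In round $i$, \pro{} sends $D+1$ field elements and \ver{} then reveals a uniformly random $r_i\in\field$. The verifier stores $O(d)$ field elements and does not evaluate $g$.
\end{lemma}

\paragraph*{The \textsc{Square} Protocol.}

\begin{lemma}[cf.\ \cite{Thaler13}]
\label{lem:square}
Let $B$ be a matrix over $\field$ with rows and columns indexed by $H^d$. A claim about $\widetilde{B^2}$ at one point reduces to a claim about $\tilde B$ at one point with error $4dh/q$. The protocol has $d+1$ rounds and sends $O(dh)$ field elements, and \ver{} stores $O(d)$ of them.
\end{lemma}
\begin{proof}
By uniqueness of extensions, $\widetilde{B^2}(x,y)=\sum_{u\in H^d}\tilde B(x,u)\tilde B(u,y)$. \textsc{SumCheck} reduces the claim to one of the form $\tilde B(x,r)\tilde B(r,y)=\gamma$, with error $2dh/q$. Let $\psi(\theta)=(1-\theta)(x,r)+\theta(r,y)$. The prover sends a polynomial $g$ of degree at most $2d(h-1)$, claimed to be $\tilde B\circ\psi$. The verifier draws $\theta\in\field$ privately and evaluates $g$ at $0$, $1$ and $\theta$ while reading it. It checks that $g(0)g(1)=\gamma$ and reveals $\theta$. The new claim is $\tilde B(\psi(\theta))=g(\theta)$. If the claim about $\gamma$ is false and the check passes, then $g\ne\tilde B\circ\psi$, and these polynomials agree at $\theta$ with probability at most $2dh/q$.
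\end{proof}

\paragraph*{The \textsc{Iterate} Protocol.}

\begin{lemma}
\label{lem:iterate}
Fix a length-preserving \pL-computable map $\Phi$. Let $z$ be a stream of $2^\ell$ bits, where $\ell=\Theta(\log n)$ is a multiple of $a$, and let $1\le T\le n^{O(1)}$. Put $\kappa=1+\log(T\log n)/\log h$. The claim that the first bit of $\Phi^T(z)$ is $1$ has a SIP with $O(T\log^2 n/\log h)$ rounds and cost $(\kappa\log n,\ \kappa hT\log^2 n)$. It has perfect completeness, soundness error $1/6$ and a polynomial-time honest prover.
\end{lemma}
\begin{proof}
Take a \pL{} machine for the bits of $\Phi$, in the following normal form. It has one binary work tape with $O(\ell)$ cells. The first $\ell$ cells hold an address, and each step may depend on the input bit at that address. A configuration is a string of $m=O(\ell)$ bits, with $a\mid m$, that lists the tape, the state and the head position. The computation for output bit $j$ starts in $(j,0,\dots,0)$. There is one accepting configuration $c^*$, whose only transition is a loop. Other halting configurations have no transition. Put $d=m/a$ and view configurations as points of $H^d$. Let $q$ be the least power of two that is at least $60\,Tmdh$.

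For $\beta\in\{0,1\}$, let $A_\beta[c,c']$ be the number modulo $2$ of transitions from $c$ to $c'$ when the addressed bit is $\beta$. Once a head position and a transition rule are fixed, the condition that $c$ moves to $c'$ is a conjunction of conditions on single pairs of bits $(c_i,c'_i)$. So $A_\beta$ is a sum of $O(m)$ products, each with $d$ factors defined on $H\times H$. Extending the factors one at a time, \ver{} can evaluate $\tilde A_\beta$ at any point in time polynomial in $h$ and $\log n$, with $O(\log n+\log q)$ extra space.

Write $z_i=\Phi^i(z)$. We reduce a claim about $\tilde z_i(r)$ to a claim about $\tilde z_{i-1}$ at one point. Let $\bar c$ be the address part of $c$, and put
\[
G(c,c')=(1-\tilde z_{i-1}(\bar c))\,\tilde A_0(c,c')+\tilde z_{i-1}(\bar c)\,\tilde A_1(c,c').
\]
The restriction of $G$ to $H^d\times H^d$ is the transition matrix $A$ of the machine on input $z_{i-1}$. Every computation path halts within $2^m$ steps, so bit $j$ of $z_i$ is $A^{2^m}[(j,0),c^*]$. By uniqueness of extensions,
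\[
\tilde z_i(r)=\widetilde{A^{2^m}}\bigl((r,0),c^*\bigr).
\]
After $m$ applications of \textsc{Square} we hold a claim about some value
\[
\tilde A(x,y)=\sum_{c,c'\in H^d}\chi(c,x)\,\chi(c',y)\,G(c,c').
\]
The summand has $2d$ variables and degree less than $3h$ in each. \textsc{SumCheck} reduces the claim to one about the summand at a random point $(c,c')$. Now \pro{} states $\tilde z_{i-1}(\bar c)$, and \ver{} checks the claim about the summand using the stated value. That value is the next claim. The error of the whole step is at most $(4m+6)dh/q\le10mdh/q$.

We start with the claim about the first bit of $z_T$ and perform $T$ such steps. Before the stream, \ver{} draws a secret point $r^*\in\field^{\ell/a}$, and during the stream it computes $\tilde z(r^*)$. In the very last \textsc{SumCheck} it uses the coordinates of $r^*$ as its challenges for the address variables. Nothing sent earlier depends on $r^*$, so the error bound is unaffected, and \ver{} can check the last claim itself. The total error is at most $10\,Tmdh/q\le1/6$.

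There are $O(Tmd)$ rounds and $O(Tmdh)$ field elements are sent. The verifier stores $O(d)$ field elements and $O(\log n)$ other bits. The stated cost follows because $d\log q=O(\kappa\log n)$. All matrices have polynomial size, so the honest prover runs in polynomial time.
\end{proof}

\noindent\textbf{Remark.} Parts of $z$ may be supplied after the input stream and before the protocol starts. They may come from \pro, or from fresh coins of \ver{} that it sends to \pro. The verifier adds each such bit to $\tilde z(r^*)$ and forgets it. Zero bits do not change $\tilde z(r^*)$, so padding is free.

\section{Isolating a Perfect Matching in General Graphs}
\label{sec:iso}

By Edmonds' theorem \cite{Edmonds}, the convex hull of the perfect matchings on $[n]$ consists of the vectors $x\ge0$ with $x(\delta(\{v\}))=1$ for all vertices $v$ and $x(\delta(S))\ge1$ for all odd sets $S$. Let $F$ be a nonempty face of this polytope, and let $E(F)$ be the set of edges used by matchings in $F$. An odd set $S$ is \emph{tight} if $x(\delta(S))=1$ throughout $F$. Two sets \emph{cross} if they are neither disjoint nor nested, and a family is \emph{laminar} if no two members cross.

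A \emph{frame} for $F$ is an inclusion-maximal laminar family $\cL$ of tight sets. It contains all singletons and has fewer than $2n$ members. The \emph{signature} of $x\in\mathbb R^E$ is the vector $(x(\delta(S)))_{S\in\cL}$. The next lemma is the standard uncrossing argument, also used in \cite{ST}.

\begin{lemma}
\label{lem:span}
If $x$ is supported on $E(F)$ and has signature zero, then $\omega\cdot x=0$ for every linear function $\omega$ that is constant on $F$.
\end{lemma}
\begin{proof}
We first show that $x(\delta(S))=0$ for every tight set $S$. Otherwise take a counterexample $S$ that crosses as few members of $\cL$ as possible. By maximality of $\cL$, it crosses some $R\in\cL$. Let $(S',S'')$ be $(S\cap R,S\cup R)$ if $|S\cap R|$ is odd, and $(S\setminus R,R\setminus S)$ otherwise. Both sets are odd. The vector
\[
\one_{\delta(S)}+\one_{\delta(R)}-\one_{\delta(S')}-\one_{\delta(S'')}
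\]
is nonnegative, and its inner product with any point of $F$ is at most $1+1-1-1=0$. Hence it vanishes on $E(F)$, and $S'$ and $S''$ are tight. Since $\cL$ is laminar, a member that crosses $S'$ or $S''$ also crosses $S$, while $R$ crosses neither. So $x(\delta(S'))=x(\delta(S''))=0$, and therefore $x(\delta(S))=0$, a contradiction.

Now let $y$ lie in the relative interior of $F$. Every constraint that holds with equality at $y$ is preserved along $x$. For small $\eta>0$ both $y+\eta x$ and $y-\eta x$ thus lie in the polytope, and hence in $F$. So $\omega\cdot x=0$.
\end{proof}

\paragraph*{Cycles and Pieces.}
An \emph{$F$-cycle} is a cycle $C=M\triangle M'$, where $M$ and $M'$ are matchings in $F$. Its edges in $M$ have sign $+1$ and its edges in $M'$ have sign $-1$. If $F$ contains two different matchings $M,M'$, then it has an $F$-cycle. Indeed, let $C$ be one cycle of $M\triangle M'$. The perfect matchings $M\triangle C$ and $M'\triangle C$ have the same midpoint as $M$ and $M'$, so they lie in $F$.

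Each matching in $F$ has exactly one edge in $\delta(S)$ for every $S\in\cL$. So $C\cap\delta(S)$ is either empty or a pair of edges with opposite signs. The \emph{chord graph} $\Gamma$ of $C$ has the edges of $C$ as its nodes and these pairs as its links. Because $\cL$ contains the singletons, consecutive edges of $C$ are linked.

Place the nodes on a circle in the order of $C$. If the links of $S$ and $S'$ had four interleaved ends, then $C$ would have vertices in each of $S\cap S'$, $S\setminus S'$ and $S'\setminus S$, contrary to laminarity. Therefore $\Gamma$ is outerplanar and has treewidth at most two. By the separator property of treewidth \cite{RS}, for every node set $U$ there is a set $Z$ of at most three nodes such that each component of $\Gamma-Z$ contains at most $|U|/2$ nodes of $U$.

For $X\subseteq C$, let $\partial X$ be the set of nodes outside $X$ that are linked to a node of $X$. We call $X$ a \emph{piece} if $|\partial X|\le12$. The \emph{vector} of $X$ has entry $\sgn(e)$ for $e\in X$ and is zero elsewhere.

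\begin{lemma}
\label{lem:split}
Every piece $X$ is a disjoint union of at most $6$ single edges and at most $18$ pieces, each of size at most $|X|/2$.
\end{lemma}
\begin{proof}
Apply the separator property to $U=X$ and to $U=\partial X$, obtaining sets $Z_1$ and $Z_2$. We may assume that $Z=Z_1\cup Z_2$ is nonempty. The single edges are the members of $X\cap Z$. The pieces are the components $Y$ of the subgraph of $\Gamma$ induced by $X\setminus Z$.

Each $Y$ lies in one component of $\Gamma-Z_1$, so $|Y|\le|X|/2$. A node of $\partial Y$ that is not in $Z$ belongs to $\partial X$, and it lies in the same component of $\Gamma-Z_2$ as $Y$. There are at most six such nodes, so $|\partial Y|\le|Z|+6\le12$.

Deleting $Z\cup\partial X$ from the circle leaves at most $18$ arcs. Each arc is connected in $\Gamma$ and is either contained in $X$ or disjoint from it. So there are at most $18$ components $Y$.
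\end{proof}

\begin{lemma}
\label{lem:signatures}
Fix $F$ and $\cL$. The vectors of all pieces of all $F$-cycles have at most $\Lambda=(4n^4)^{144}$ different signatures, including the zero signature.
\end{lemma}
\begin{proof}
Fix an edge $f=uv$ with $u<v$. For $S\in\cL$ with $f\in\delta(S)$, let $U_S$ be whichever of $S$ and $[n]\setminus S$ contains $u$. These sets form a chain under inclusion. Indeed, members of $\cL$ with a common vertex are nested, and a member containing only the end $u$ is disjoint from a member containing only the end $v$. List these members $S$ by increasing $U_S$, breaking ties by a fixed rule. An \emph{interval} is a set of consecutive members in the list of some edge. The lists depend only on $\cL$. There are at most $4n^4$ vectors $\pm\one_I$ with $I$ an interval, counting the zero vector.

Let $x$ be the vector of a piece $X$ of a cycle $C$. If $\partial X$ is empty, then $X$ is empty or equal to $C$, and the signature is zero. Otherwise $X$ is a union of at most $12$ arcs of $C$. The value $x(\delta(S))$ is nonzero only if $C\cap\delta(S)=\{e,f\}$ with $e\in X$ and $f\notin X$. In that case $f\in\partial X$ and the value is $-\sgn(f)$. So the signature equals
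\[
-\sum_{f\in\partial X}\sgn(f)\,\one_{I_f},\qquad I_f=\{S\in\cL: C\cap\delta(S)=\{e,f\}\text{ for some }e\in X\}.
\]
Fix $f=uv\in\partial X$ and follow the path $C-f$ from $u$ to $v$. For each $S$ in the list of $f$, the path leaves $U_S$ exactly once, by the other edge of $C\cap\delta(S)$. As $U_S$ grows, this edge moves monotonically along the path. Each arc of $X$ is a subpath, so $I_f$ is a disjoint union of at most $12$ intervals. The signature is thus a sum of $144$ vectors of the form $\pm\one_I$, some of which may be zero.
\end{proof}

\paragraph*{The Weights.}
Let $J=\lceil\log n\rceil$, let $k\ge1$, and let $p$ be the least prime above $2^k$. Number the pairs in $E$ as $e_1,e_2,\dots$. For $0\le t<2^k$ define $\omega_t(e_j)=t^j\bmod p$.

\begin{theorem}
\label{thm:iso}
There is an absolute constant $\alpha\ge3$ with the following property. Let $F_0$ be any nonempty face. Draw $t_1,\dots,t_J$ independently and uniformly from $\{0,\dots,2^k-1\}$, and let $F_i$ be the face of $F_{i-1}$ on which $\omega_{t_i}$ is maximum. Then $F_J$ is a single matching, except with probability at most $n^\alpha/2^k$.
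\end{theorem}
\begin{proof}
We may assume $2^k>n^\alpha$, so that $p>48$. Sets tight for $F_{i-1}$ are tight for $F_i$. Hence we can choose frames $\cL_0\subseteq\cL_1\subseteq\cdots$ for $F_0,F_1,\dots$, with $\cL_i$ depending only on $t_1,\dots,t_i$. Let $\cP_i$ consist of the zero vector and the vectors of all pieces of size at most $2^i$ of all $F_i$-cycles, with respect to $\cL_i$. Let $\cQ_i$ be the set of sums of $24$ vectors, each of which is in $\cP_i$ or is a signed unit vector.

First, $\cP_i\subseteq\cQ_{i-1}$. Indeed, an $F_i$-cycle is an $F_{i-1}$-cycle, and its chord graph for $\cL_{i-1}$ is a subgraph of its chord graph for $\cL_i$. So a piece for $\cL_i$ is a piece for $\cL_{i-1}$, and Lemma~\ref{lem:split} applies to it.

Say that phase $i$ \emph{succeeds} if $x\mapsto\omega_{t_i}\cdot x$ is injective on $\cQ_{i-1}$. Suppose it does, and let $x,x'\in\cP_i$ have the same signature for $\cL_i$. Both are supported on $E(F_i)$, and $\omega_{t_i}$ is constant on $F_i$. Lemma~\ref{lem:span} gives $\omega_{t_i}\cdot x=\omega_{t_i}\cdot x'$, so $x=x'$. Thus the members of $\cP_i$ have distinct signatures, and $|\cP_i|\le\Lambda$ by Lemma~\ref{lem:signatures}. Also $|\cP_0|\le n^2+1\le\Lambda$.

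Condition on $t_1,\dots,t_{i-1}$ for which all earlier phases succeed. Then $\cQ_{i-1}$ is a fixed set of at most $(2\Lambda)^{24}$ vectors. The difference $y$ of two distinct members has integer entries of absolute value at most $48$. So $\sum_jy(e_j)t^j$ is a nonzero polynomial modulo $p$, with at most $n^2$ roots. Hence phase $i$ fails with probability at most $(2\Lambda)^{48}n^2/2^k$. For a suitable $\alpha$, all phases succeed except with probability $n^\alpha/2^k$.

Suppose that they all succeed and that $F_J$ contains two matchings. Then there is an $F_J$-cycle. The whole cycle is a piece of size at most $n\le2^J$, with a nonzero vector and signature zero. The zero vector is also in $\cP_J$ and has the same signature, a contradiction.
\end{proof}

The perfect matchings of any graph on $[n]$ span a face. Taking $k=O(\log n)$, the functions $\sum_i(np)^{J-i}\omega_{t_i}$ therefore form a family of $n^{O(\log n)}$ weight functions, with values at most $n^{O(\log n)}$, that isolates a perfect matching in every graph that has one.

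\section{SIP for Maximum-Weight-Matching with Polynomial Weights}
\label{sec:small}

We turn Theorem~\ref{thm:iso} into a determinant by giving each phase its own variable, as in \cite{FGT}. Let $k=O(\log n)$ and let $\KK$ be the field of order $2^{2k}$. A \emph{seed} is a tuple $s=(t_1,\tau_1,\dots,t_J,\tau_J)$ with $0\le t_i<2^k$ and $\tau_i\in\KK$. It has $3kJ=O(\log^2 n)$ bits. Put $\xi_e=\prod_i\tau_i^{\omega_{t_i}(e)}$. Let $A$ be the symmetric matrix over $\KK[y]$ with zero diagonal and entries $A_{uv}=\xi_{uv}\,y^{w(uv)}$. Define $\est_s(w)=\frac12\deg_y\det A$, with value $0$ if the determinant vanishes.

\begin{lemma}
\label{lem:est}
For every $s$ and $w$ we have $\est_s(w)\le\opt(w)$. For every $w$, a uniformly random seed gives equality except with probability at most $2n^\alpha/2^k$. For polynomially bounded weights, the map $(s,w)\mapsto\est_s(w)$ is \pL-computable.
\end{lemma}
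\begin{proof}
In characteristic two the matrix $A$ is alternating, so $\det A$ is the square of its Pfaffian
\[
\sum_M y^{w(M)}\prod_{i=1}^J\tau_i^{\omega_{t_i}(M)},
\]
where $M$ ranges over all perfect matchings. This proves the inequality.

Let $F_0$ be the face on which $w$ is maximum. Regard the coefficient of $y^{\opt(w)}$ in the Pfaffian as a polynomial in $\tau_1,\dots,\tau_J$. If $F_J$ is a single matching, that matching alone contributes the lexicographically largest monomial, so the polynomial is nonzero. Its degree is at most $Jnp/2\le Jn2^k$. By the Schwartz--Zippel lemma it vanishes at the random point with probability at most $Jn/2^k$. Together with Theorem~\ref{thm:iso}, this gives the second statement.

The prime $p$, an irreducible polynomial defining $\KK$, and each $\xi_e$ can be computed in logarithmic space. Given $D$ and $j$, a nondeterministic logspace machine guesses a path in the determinant digraph of Section~\ref{sec:prelim}. It maintains the product of the labels, which is one monomial $\zeta y^{D'}$ with $\zeta\in\KK$. It accepts if it reaches the sink with $D'=D$ and with bit $j$ of $\zeta$ equal to $1$. Addition in $\KK$ is bitwise, so the parity of the accepting paths is bit $j$ of the coefficient of $y^D$ in $\det A$. With this oracle, a logspace machine finds the degree.
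\end{proof}

\begin{corollary}
\label{cor:qnc}
For general graphs with polynomially bounded weights, $\opt(w)$ can be computed by uniform circuits of depth $O(\log^2 n)$ and size $n^{O(\log n)}$, and in deterministic space $O(\log^2 n)$.
\end{corollary}
\begin{proof}
If $2^k>2n^\alpha$, then $\opt(w)=\max_s\est_s(w)$. There are $n^{O(\log n)}$ seeds, and each estimate is computed in $\mathrm{NC}^2$.
\end{proof}

\paragraph*{The Protocol.}
Let $W\le n^{O(1)}$, and let $k$ be least with $2^k\ge12n^\alpha$. The parties work on a record $z$ with fields of fixed lengths, padded with zeros as Lemma~\ref{lem:iterate} requires. The fields are a flag bit, a header with $n$ and $W$, the raw input stream, a number $K$, and two seeds $s$ and $s'$.
\begin{enumerate}
\item \ver{} enters the header and the input stream into its sketch $\tilde z(r^*)$.
\item \pro{} sends the claimed optimum $K$ and a seed $s$. Then \ver{} draws and sends a uniformly random seed $s'$. All three are entered into the sketch.
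\item Let $\Phi$ be the map that adds up the tokens to obtain $w$, and sets the flag to $1$ if $K=\max(\est_s(w),\est_{s'}(w))$ and to $0$ otherwise. The parties run \textsc{Iterate} with $T=1$, and \ver{} outputs $K$ if that protocol accepts.
\end{enumerate}

\paragraph*{Correctness.}
Iterated integer addition is in logspace, so $\Phi$ is \pL-computable by Lemma~\ref{lem:est}. The honest prover computes $K=\opt(w)$ and samples seeds until it finds one with $\est_s(w)=K$. Estimates never exceed the optimum, so the flag is $1$ for every $s'$.

For soundness, $\est_{s'}(w)=\opt(w)$ except with probability $1/6$. In that event the maximum of the two estimates is $\opt(w)$, whatever $s$ is. A wrong $K$ then gives flag $0$, and \textsc{Iterate} accepts with probability at most $1/6$.

\paragraph*{Complexity.}
The second step sends $O(\log^2 n)$ bits, and the seeds are not stored. Lemma~\ref{lem:iterate} accounts for the rest.

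\begin{theorem}
\label{thm:small}
Let $h$ be a power of two with $2\le h\le n$, and put $\kappa=1+\log\log n/\log h$. For general graphs with polynomially bounded weights, the maximum weight of a matching has a SIP with perfect completeness, $O(\log^2 n/\log h)$ rounds and cost $(\kappa\log n,\ \kappa h\log^2 n)$.
\end{theorem}

The three rows for this theorem in Table~\ref{tab:results} take $h=\Theta(n^\eps/\log^2 n)$, $h=\Theta(\log^\eps n)$ and $h=2$. In the last two cases \ver{} spends polylogarithmic time on each input bit, and polylogarithmic time in total after the stream.

\medskip\noindent\textbf{Remark.} If the matching itself is wanted, \pro{} appends it to the record and $\Phi$ also checks that it is a matching of weight $K$. This adds $O(\rho\log n)$ bits.

\section{SIP for Maximum-Weight-Matching with Arbitrary Weights}
\label{sec:large}

All weight functions in this section are nonnegative and integral. For a perfect matching $M$ on $[n]$, let $\gap_w(M)=\opt(w)-w(M)$. Write $w\sim g$ if
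\[
\min(n,\gap_w(M))=\min(n,\gap_g(M))\qquad\text{for every perfect matching }M.
\]
This is an equivalence relation. It survives the addition of a new digit.

\begin{lemma}
\label{lem:digit}
Let $w\sim g$, let $b\ge2$ be an integer, and let $d\colon E\to\{0,\dots,b-1\}$. Then $bw+d\sim bg+d$, and
\[
\opt(bw+d)-b\opt(w)=\opt(bg+d)-b\opt(g).
\]
\end{lemma}
\begin{proof}
Put $\phi_w(M)=(bw+d)(M)-b\opt(w)=d(M)-b\gap_w(M)$, and define $\phi_g$ in the same way. If $\gap_w(M)<n$, the two gaps agree and $\phi_w(M)=\phi_g(M)$. Otherwise both gaps are at least $n$, and both values are at most $(b-1)n/2-bn\le-n$. Each function is nonnegative on a matching of gap zero. So they have the same maximum $\phi^*\ge0$, which is the stated identity. The new gaps are $\phi^*-\phi_w(M)$ and $\phi^*-\phi_g(M)$. They are equal or both at least $n$.
\end{proof}

\paragraph*{Compressing the Weights.}
We need the following form of matching duality.

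\begin{theorem}[Cunningham and Marsh \cite{CM}]
\label{thm:cm}
For integer edge weights $c$ on a graph, there are numbers $y_v\ge0$ for the vertices and $z_S\ge0$ for the odd sets such that $\{S:z_S>0\}$ is laminar, every edge satisfies $y_u+y_v+\sum_{S\ni u,v}z_S\ge c(uv)$, and $\sum_vy_v+\sum_Sz_S(|S|-1)/2$ is the maximum weight of a matching.
\end{theorem}

Given a weight function $f$, let $\mu_v$ be the optimum after all edges at $v$ are given weight zero. Following \cite{CGS}, put
\[
c(uv)=f(uv)+\mu_u+\mu_v .
\]
Let $0=\beta_0<\beta_1<\dots<\beta_r$ be the distinct numbers among $0$ and the values of $c$ on $E$. We shorten every distance between consecutive values to at most $n$, and define
\[
\textsc{Compress}(f)(e)=\sum_{j\ge1:\ \beta_j\le c(e)}\min(n,\beta_j-\beta_{j-1}).
\]
These weights are at most $n^3/2$. They can be computed in logspace from $f$ and the numbers $\mu_v$.

\begin{lemma}
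\label{lem:compress}
$\textsc{Compress}(f)\sim f$.
\end{lemma}
\begin{proof}
Add a vertex $o$, joined to all others by edges of $f$-weight zero. Put $\mu_o=\opt(f)$ and extend $c$ by the same formula. For every vertex $v$, including $o$, the number $\mu_v$ is the maximum $f$-weight of a matching that misses exactly $v$. Such a matching $M$ has
\[
c(M)=f(M)-\mu_v+\mu,\qquad\text{where }\mu=\sum_u\mu_u .
\]
Since $c\ge0$, every matching extends without loss to one that misses exactly one vertex. So the maximum $c$-weight of a matching is $\mu$, and every vertex is missed by some matching of this weight. In particular, an $f$-optimal perfect matching $M^*$ on $[n]$ has $c$-weight $\mu$.

Take $y$ and $z$ from Theorem~\ref{thm:cm} for the weights $c$. Complementary slackness gives $y=0$. It also shows that $c(e)=\sum_{S\supseteq e}z_S$ for $e\in M^*$, and that $M^*$ has $(|S|-1)/2$ edges inside every $S$ with $z_S>0$.

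Fix $j\ge1$ and let $E_j=\{e\in E:c(e)\ge\beta_j\}$. Let $\mathcal S_j$ consist of the maximal sets among those $S$ with $z_S>0$ and $\sum_{R\supseteq S}z_R\ge\beta_j$. Its members are disjoint. By dual feasibility and laminarity, each edge of $E_j$ lies inside one of them. So a matching has at most $\sum_{S\in\mathcal S_j}(|S|-1)/2$ edges in $E_j$. The matching $M^*$ has exactly this many edges inside members of $\mathcal S_j$, and all of them lie in $E_j$. Hence
\[
D_j(M)=|M^*\cap E_j|-|M\cap E_j|
\]
is a nonnegative integer for every perfect matching $M$ on $[n]$. With $g=\textsc{Compress}(f)$ we have
\begin{align*}
\gap_f(M)=c(M^*)-c(M)&=\sum_j(\beta_j-\beta_{j-1})\,D_j(M),\\
g(M^*)-g(M)&=\sum_j\min(n,\beta_j-\beta_{j-1})\,D_j(M).
\end{align*}
The second sum is nonnegative, so $M^*$ is optimal for $g$ and this sum is $\gap_g(M)$. If some $j$ has $D_j(M)\ge1$ and $\beta_j-\beta_{j-1}>n$, both sums are at least $n$. Otherwise they are equal.
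\end{proof}

\paragraph*{The Protocol.}
Let $b$ be the power of two with $n\le b<2n$, and let $T=\lceil\log_b(W+1)\rceil$. Let $d_i(e)$ be the $i$th most significant of the $T$ digits of $w(e)$ in base $b$. Starting from $g_0=0$ and $K_0=0$, define
\begin{equation}
\label{eq:scale}
f_i=bg_{i-1}+d_i,\qquad K_i=bK_{i-1}+\opt(f_i)-b\opt(g_{i-1}),\qquad g_i=\textsc{Compress}(f_i).
\end{equation}
One step makes $n+2$ calls to $\opt$, all on weights at most $2n^4$. Let $k$ be least with $2^k\ge12(n+2)Tn^\alpha$. Then $k=O(\log n)$, because $\log W$ is polynomially bounded.
\begin{enumerate}
\item The parties form the record of Section~\ref{sec:small}, with $K$, $s$ and $s'$ chosen as described there. It has three more fields, initially zero, for $i$, $g_i$ and $K_i$.
\item Let $\Phi$ be the map that increments $i$ and performs one step of \eqref{eq:scale}, with each call to $\opt$ replaced by $\max(\est_s,\est_{s'})$. It sets the flag to $1$ exactly when $K_i=K$. Values that do not fit their fields are replaced by zero.
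\item The parties run \textsc{Iterate} on $\Phi^T$, and \ver{} outputs $K$ if that protocol accepts.
\end{enumerate}

\begin{theorem}
\label{thm:main}
Let $h$ be a power of two with $2\le h\le n$. Put $\lambda=\log(nW)$ and $\kappa=1+\log\lambda/\log h$. For general graphs with incrementally specified weights in $\{0,\dots,W\}$, the maximum weight of a matching has a SIP with $O(\lambda\log n/\log h)$ rounds and cost
\[
\bigl(\kappa\log n,\ \ \kappa h\lambda\log n\bigr).
\]
The verifier is uniform, completeness is perfect, and the honest prover runs in expected polynomial time.
\end{theorem}
\begin{proof}
Let $w_0=0$ and $w_i=bw_{i-1}+d_i$, so that $w_T=w$. We claim that the exact recurrence \eqref{eq:scale} satisfies $g_i\sim w_i$ and $K_i=\opt(w_i)$. This holds for $i=0$. If it holds for $i-1$, then Lemma~\ref{lem:digit} gives $f_i\sim w_i$ and $K_i=\opt(w_i)$, and Lemma~\ref{lem:compress} gives $g_i\sim f_i$. In particular $K_T=\opt(w)$.

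The exact recurrence calls $\opt$ on at most $(n+2)T$ weight functions, and these depend only on $w$. Call a seed \emph{good} if its estimate is correct on all of them. By Lemma~\ref{lem:est}, a random seed is good with probability at least $5/6$. Suppose that $s$ or $s'$ is good. Estimates never exceed the optimum, so by induction over the calls the iterates of $\Phi$ follow the exact recurrence. The final flag is then $1$ exactly when $K=\opt(w)$.

The honest prover runs the exact recurrence with a polynomial-time matching algorithm and samples until it finds a good $s$. This gives perfect completeness. A wrong $K$ is accepted only if $s'$ is not good or \textsc{Iterate} errs, which has probability at most $1/3$.

The map $\Phi$ is \pL-computable by Lemma~\ref{lem:est} and closure under composition. Sending $K$ and the seeds takes $O(\lambda+\log^2 n)$ bits. Since $T\log n=O(\lambda)$, Lemma~\ref{lem:iterate} gives the stated bounds.
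\end{proof}

\section{Streaming Interactive Proofs for Approximate Metric TSP}

The map $\Phi$ can apply any logspace transformation to the stream before it solves a matching problem. This is enough to run Christofides' algorithm \cite{Christofides}. For comparison, \cite{ADRV} verifies a $(3/2+\eps)$-approximation with $O(n\log^2 n/\eps)$ communication.

\begin{theorem}
Let the weights form a metric on the complete graph, and let $\mathrm{TSP}$ be the cost of an optimal tour. A number between $\mathrm{TSP}$ and $\frac32\mathrm{TSP}$ can be verified within the bounds of Theorem~\ref{thm:main}.
\end{theorem}
\begin{proof}
Order the edges by weight, breaking ties by index. An edge belongs to the minimum spanning tree $Q$ exactly when earlier edges do not connect its ends. So $Q$ and its set $O$ of odd-degree vertices are computable in logspace \cite{Reingold}. Put $w'(uv)=W+1-w(uv)$ for $u,v\in O$, and $w'(uv)=0$ otherwise. Every maximum weight matching for $w'$ contains a perfect matching of $O$. The minimum cost of a perfect matching of $O$ is therefore $(W+1)|O|/2-\opt(w')$. Adding $w(Q)$ gives a number in the required range \cite{Christofides}. Run the protocol of Section~\ref{sec:large} on $w'$, with the flag comparing $K$ to this number.
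\end{proof}

\section{Limits on Space and Communication}
\label{sec:limits}

Both statements below use standard arguments. They hold already for unweighted bipartite graphs and streams without deletions.

\begin{proposition}
Every SIP for the size of a maximum matching uses $\Omega(\log n)$ bits of space.
\end{proposition}
\begin{proof}
Use vertices $x_i,y_i,z_i$ for $i\le r=\lfloor n/3\rfloor$. For $I\subseteq[r]$ of size $\lfloor r/2\rfloor$, let $D_I$ be the distribution of the verifier's memory after the edges $x_iy_i$, $i\in I$. For $I\ne I'$, append an edge $y_iz_i$ with $i\in I\setminus I'$. The two answers are $|I|$ and $|I|+1$. The honest prover for the first input makes \ver{} output $|I|$ with probability at least $2/3$ from $D_I$, and at most $1/3$ from $D_{I'}$. So these $2^{\Omega(n)}$ distributions are pairwise at total variation distance at least $1/3$. By a volume argument, there are at most $2^{O(2^s)}$ such distributions on $2^s$ states. Hence $s=\Omega(\log n)$.
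\end{proof}

\begin{proposition}
Let $C(n)\ge\log n$ be nondecreasing and space-constructible. Suppose that the size of a maximum matching has a SIP with a uniform verifier whose space, number of coins and communication are at most $C(n)$. Then directed reachability on $n$ vertices can be decided in deterministic space $O(C(2n))$.
\end{proposition}
\begin{proof}
Given a digraph and distinct vertices $s,t$, take a left copy of each vertex other than $t$ and a right copy of each vertex other than $s$. Join the left copy of $u$ to the right copy of $v$ if $u=v$ or if $(u,v)$ is an arc. This graph has a matching of size $n-1$ exactly when $t$ is reachable from $s$.

Write $C=C(2n)$. By inserting dummy bits, we may assume that the parties alternate single bits for a fixed number $O(C)$ of steps. Give each complete transcript the number of coin strings that are consistent with it and lead to the output $n-1$. This number is computable in space $O(C)$ by simulating \ver. In the tree of transcripts, take sums at moves of \ver{} and maxima at moves of \pro. The value at the root is the number of coin strings on which the best prover obtains that output, so it decides reachability.

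Replace a leaf of value $j$ by a directed path of length $j+2$, sums by series compositions and maxima by parallel compositions. The result is a series-parallel digraph of size $2^{O(C)}$. Its longest path has length equal to the root value plus a known offset, since all strategies select equally many leaves. Longest paths in series-parallel graphs are computable in logarithmic space \cite{JT}, which here is $O(C)$.
\end{proof}

For polynomial weights and $h=2$, our protocol has $C(n)=O(\log^2 n\log\log n)$, coins included. Savitch's bound for reachability is $O(\log^2 n)$.

\section{Discussion and Future Directions}

The main question left open is the number of rounds. Can matching be verified with polylogarithmic cost in $O(\log n)$ rounds, or with $n^{1-\eps}$ communication and polylogarithmic space in a constant number of rounds? Our protocol performs $\Theta(\log n)$ squarings in sequence, and each must finish its sum-check before the next begins. We did not find a way to overlap them. The constant-round protocols of \cite{RRR,GR} apply to small-space and $\mathrm{NC}^1$ computations, which are not known to include matching.

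The factor $\log\log n$ in Theorem~\ref{thm:small} comes from a union bound over $\log^2 n$ rounds, and we do not know whether it is necessary. We have also made no attempt to optimize the constant $\alpha$. It is very large, and so is the exponent in the prover's running time.

\end{document}
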